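\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\pw}{\mathcal{P}}
\newcommand{\ctb}{\mathcal{P}_{\omega_1}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\Hull}{\mathrm{Hull}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\rest}{\mathord{\upharpoonright}}
\newcommand{\chang}{\twoheadrightarrow}

\title{The club filter in Nairian models and Chang's Conjecture at every cardinal}
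\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in a minimal Nairian model of determinacy the club filter on $\ctb(Z)$, computed inside the model, is an ultrafilter for every set $Z$. Forcing Choice over the model, we obtain GCH together with $(\lambda^+,\lambda)\chang(\omega_1,\omega)$ for every infinite cardinal $\lambda$, regular or singular. By a result announced by Sargsyan, the hypothesis is weaker than a Woodin limit of Woodin cardinals.
\end{abstract}

How strong are the failures of Jensen's square principle at singular cardinals? The question is central because the known lower bounds for the Proper Forcing Axiom pass through failures of square. Steel \cite{PFA} derived $AD^{L(\bR)}$ from the failure of $\square_\kappa$ at a singular strong limit $\kappa$. Sargsyan \cite{Sa} derived a non-tame mouse and conjectured that one should reach a subcompact cardinal. His program was to measure such statements against theories of determinacy.

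Determinacy has since been found to give \emph{upper} bounds as well. Let $(\dagger)$ be the theory
\begin{center}
$ZF+AD_{\bR}+{}$``$\Theta$ is regular''${}+HPC+V=L(\pw(\bR))+{}$``there is a minimal Nairian model.''
\end{center}
Here $HPC$ is Steel's Hod Pair Capturing. Nairian models are recalled in Section~\ref{nairian}.

\begin{theorem}[Blue--Larson--Sargsyan, \cite{BLS2}]
Assume $(\dagger)$. A minimal Nairian model has a forcing extension satisfying ZFC in which $\square_\kappa$ fails for every uncountable $\kappa$.
\end{theorem}

Sargsyan has announced that $(\dagger)$ is consistent relative to a Woodin limit of Woodin cardinals (see \cite{BLS2,MS}), so the failure of square is far weaker than was expected. This raises two questions. How much of the structure that determinacy imposes on the reals can it impose on \emph{all} sets? And how much of the combinatorics of singular cardinals comes with that structure?

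A basic test for the first question is the club filter. Without Choice, we let the \emph{club filter on $\ctb(Z)$} be generated by the sets $\{X\cap Z: X\in C\}$, where $C$ is a club in $\ctb(Z')$ for some $Z'\supseteq Z$. Under Choice this is the usual filter. Solovay \cite{So} showed that under $AD_{\bR}$ it is an ultrafilter for $Z=\bR$.

Models of determinacy in which $\omega_1$ is supercompact were built by Woodin \cite{Wo} and by Blue, Larson and Sargsyan \cite{BLS1}; see also \cite{GMS}. Their measures come from the clubs of a larger universe, which the model need not contain. Goldberg and Sargsyan \cite{GS} proved that in a Nairian model these measures are unique, and they record that the related quasi-club conjecture of Sargsyan is open. We show that a minimal Nairian model contains the clubs itself.

\begin{theorem}[Main Theorem]\label{main}
Assume $(\dagger)$ and let $N$ be a minimal Nairian model. Then $N$ satisfies that for every nonempty set $Z$, the club filter on $\ctb(Z)$ is an ultrafilter. For a $\subseteq$-cofinal class of sets $Z$, every subset of $\ctb(Z)$ in $N$ contains or is disjoint from a club subset of $\ctb(Z)$ that belongs to $N$.
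\end{theorem}

We prove more. In $N$, every property of a countable elementary submodel and a generic filter over it is decided by a single condition (Theorem~\ref{capturing}).

For the second question, recall that $(\lambda^+,\lambda)\chang(\omega_1,\omega)$ says that every structure on $\lambda^+$ in a countable language has an elementary substructure of size $\omega_1$ whose intersection with $\lambda$ is countable. For $\lambda$ singular of cofinality $\omega$ this is a very strong failure of square: it refutes weak square, approachability and the existence of good scales (see \cite{FM}).

Levinski, Magidor and Shelah \cite{LMS} obtained the instance $\lambda=\aleph_\omega$ from more than a huge cardinal, and Hayut \cite{Ha} reduced the hypothesis to a degree of supercompactness. Eskew and Hayut obtained all regular $\lambda$ at once from a huge cardinal \cite{EH1}. They obtained all singular $\lambda<\aleph_{\omega^\omega}$ at once from a hypothesis beyond supercompactness \cite{EH2}. We know of no earlier proof, from any large cardinal hypothesis, that all instances can hold together.

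\begin{theorem}\label{cc}
Assume $(\dagger)$. A minimal Nairian model has a forcing extension satisfying $ZFC+GCH$ and the following statements.
\begin{enumerate}
\item For every infinite cardinal $\lambda$, $(\lambda^+,\lambda)\chang(\omega_1,\omega)$.
\item For every infinite $\lambda$, every subset of $\ctb(\lambda)$ that is definable from a countable sequence of ordinals contains or is disjoint from a club. Every subset of $\lambda^\omega$ so definable has the Baire property.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{con}
The theory in Theorem~\ref{cc} is consistent relative to $(\dagger)$. Granting Sargsyan's announced result, it is consistent relative to a Woodin limit of Woodin cardinals.
\end{corollary}

\noindent\textbf{Remark.} Only the last sentence of Corollary~\ref{con} depends on the announced result. Everything else uses the theorems quoted in Section~\ref{prelim} and standard facts. We prove no new lower bound, so the exact strength of these statements remains open.

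Several ideas are borrowed. Comparing a hull with its direct limit map through the Dodd--Jensen property is in the spirit of Sargsyan's condensing sets \cite{ST}. Reading off the truth about a Chang-type model from a derived model is due to Woodin, Steel and Sargsyan. Obtaining Chang's Conjecture by repeated end extension goes back to Shelah \cite{Sh}. The main new step is Theorem~\ref{local}.

\section{Preliminaries}\label{prelim}

We assume $(\dagger)$ throughout, so DC holds. A \emph{club} in $\ctb(Z)$ is a cofinal set closed under unions of increasing $\omega$-chains. If $X\prec V_\theta$ is countable and contains $Z$ and such a club, then $X\cap Z$ belongs to the club.

If $X$ is a countable elementary submodel and $\bP\in X$ is a poset, an \emph{$X$-generic} filter is a filter on $\bP\cap X$ that meets every dense set in $X$. If $h$ is such a filter and $\dot s\in X$ names an $\omega$-sequence of ordinals, then $\dot s^h$ is the sequence whose $n$th value is the one forced by a condition in $h$.

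\subsection{Hod pairs}

A \emph{pair} is a least branch hod pair $(Q,\Lambda)$ with scope $HC$ and $Q\models ZFC$. Iterates are countable and nondropping, and they carry the tail strategy. We write $M_\infty(Q,\Lambda)$ for the direct limit of all iterates, and $\pi_{Q,\Lambda}$ for the direct limit map. Every countable subset of the limit lies in the range of the map of a single iterate. We write $\Psi^k$ for the pullback of a strategy $\Psi$ by $k$.

\begin{fact}[Steel, \cite{St1,St2}]\label{pairs}\
\begin{enumerate}
\item If $(R,\Psi)$ is a pair and $k:Q\to R$ is elementary, then $(Q,\Psi^k)$ is a pair. An iteration $i:Q\to Q_1$ by $\Psi^k$ copies to an iteration $j:R\to R_1$ by $\Psi$. The copy map $k_1$ satisfies $k_1\circ i=j\circ k$ and pulls the tail strategy of $R_1$ back to that of $Q_1$.
\item If $i:Q\to Q_1$ is an iteration map by $\Lambda$, then $\Lambda$ is the $i$-pullback of its tail.
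\item The mouse order $\le^*$ prewellorders the pairs. Equivalent pairs have a common iterate, and hence the same limit. If $k:Q\to R$ is elementary, then $(Q,\Psi^k)\le^*(R,\Psi)$. If these two pairs are equivalent, then $\pi_{Q,\Psi^k}(\alpha)\le\pi_{R,\Psi}(k(\alpha))$ for all $\alpha$ (Dodd--Jensen).
\item If $\delta$ is a cutpoint Woodin cardinal of $Q$, then $\pi_{Q,\Lambda}\rest (Q|\delta)$ is the direct limit map of $(Q|\delta,\Lambda_{Q|\delta})$. The limit of the latter pair is $M_\infty(Q,\Lambda)|\pi_{Q,\Lambda}(\delta)$.
\item (Generic interpretability.) Suppose $\delta<\delta^*$, $\delta^*$ is Woodin in $Q$, and $k$ is $Q$-generic for a poset of size $<\delta^*$. Then $\Lambda_{Q|\delta}\rest HC^{Q[k]}$ is definable over $Q[k]$, with $Q$ as a predicate, from $\delta$ and $\delta^*$. The definition is uniform.
\item $\HOD\cap V_\Theta$ is the universe of a least branch premouse $\cH$. Each successor member $\eta$ of the Solovay sequence is a cutpoint Woodin cardinal of $\cH$, and $\cH|\eta$ is the limit of a pair.
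\end{enumerate}
\end{fact}

\subsection{Nairian models}\label{nairian}

Let $I_\xi=\bigcup_{\gamma<\xi}\gamma^\omega$. Following \cite{GS}, a \emph{Nairian model} is a model $N=\HOD_{I_\xi}\cap V_\xi$, where $\xi<\Theta$ is strongly inaccessible in $\HOD_{I_\xi}$. It satisfies $ZF+DC$.

A subset of a member of $N$ belongs to $N$ as soon as it is ordinal definable from a member of $I_\xi$. In $N$, every nonempty set is a surjective image of some $\gamma^\omega$. Hence every countable subset of a member of $N$ belongs to $N$.

We fix a Nairian model $N$ that is \emph{minimal} in the sense of \cite[Definition 1.1]{BLS2}. Let $\langle\kappa_\alpha:\alpha<\xi\rangle$ enumerate the ${<}\xi$-strong cardinals of $\cH$ and their limits, and put $\kappa_{-1}=\omega$. We use minimality only through the next two facts.

\begin{fact}[Blue--Larson--Sargsyan, \cite{BLS2}]\label{structure}\
\begin{enumerate}
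\item If $\alpha\ge-1$ and $0<d<\kappa_{\alpha+1}$, then there is a surjection from $\kappa_\alpha^\omega$ onto $d$ that is ordinal definable from an element of $\kappa_{\alpha+1}^\omega$.
\item If $\alpha$ is a nonzero limit ordinal, then $\kappa_\alpha$ is singular in $\cH$.
\item In $N$, every set is included in a transitive set $Z_0$, closed under pairs, for which there are arbitrarily large limit ordinals $\theta$ with the following two properties. There is no cofinal map from $Z_0$ to $\theta$. For every $a\in V_\theta$ there is an $M\prec V_\theta$ with $Z_0\cup\{a\}\subseteq M$ that is a surjective image of $Z_0$.
\end{enumerate}
\end{fact}

Clause 1 comes from \cite[Theorem 1.3(2),(6)]{BLS2}. Clause 2 is part of the definition of minimality. Clause 3 comes from the Axiom of Harmony and the Reflection Principle of \cite{BLS2}, as restated in \cite[Section 2]{MS}: take for $Z_0$ a successor level of the $\mathsf H$-hierarchy. We call a pair $(Z_0,\theta)$ as in clause 3 \emph{suitable}.

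\begin{fact}[{\cite[Theorem 8.7]{BLS2}; see also \cite{MS}}]\label{choice}
Let $\bC=\mathrm{Col}(\omega_1,\bR)$. Over $N^{\bC}$ there is a full support class iteration of collapses, with initial segments $\bQ_\beta$, such that for generic $G*H$:
\begin{enumerate}
\item $N[G][H]\models ZFC+GCH$, the forcing theorem holds, and every set of $N[G][H]$ lies in some $N[G][H_\beta]$;
\item $N[G]\models DC_{\omega_1}$, and every $\bQ_\beta$ is ${<}\omega_2$-directed closed in $N[G]$;
\item the whole forcing is homogeneous and adds no $\omega$-sequence of members of $N$.
\end{enumerate}
\end{fact}

\subsection{Vop\v enka algebras}

For $\gamma<\xi$, let $\langle A^\gamma_b:b\in\bB_\gamma\rangle$ be the canonical enumeration of the nonempty OD subsets of $\gamma^\omega$. The index set $\bB_\gamma$ is an ordinal, and it is below $\xi$ because the enumeration lies in $N$. Order $\bB_\gamma$ by inclusion of the sets $A^\gamma_b$. The resulting poset belongs to $\cH|\xi$.

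For $s\in\gamma^\omega$, the filter $g_s=\{b:s\in A^\gamma_b\}$ is $\HOD$-generic, and the canonical name $\dot s_\gamma$ evaluates to $s$. We code finite or countable tuples of ordinals and $\omega$-sequences as single $\omega$-sequences, by recursive rearrangements of coordinates.

\section{The proof of Theorem~\ref{main}}

Fix a limit ordinal $\Omega>\Theta+\omega$ such that $V_\Omega$ reflects enough formulas. Call a set \emph{basic} if it is definable in $V_\Omega$ from $\xi$.

\begin{lemma}\label{delta}
There are a successor member $\delta>\xi$ of the Solovay sequence, a tuple $\vec a$ of ordinals below $\delta$, and a formula $\psi$ with the following property. If $M$ is a transitive model of ZF containing $\bR$ and a surjection from $\bR$ onto $\delta$, then $s\in A^\gamma_b$ iff $M\models\psi(s,\gamma,b,\vec a)$.
\end{lemma}

\begin{proof}
The relation ``$s\in A^\gamma_b$'' is definable from finitely many ordinals over some $L_\alpha(\pw(\bR))$. Let $\pw_\theta(\bR)$ be the collection of sets of Wadge rank $<\theta$. Since $\Theta$ is regular, there is a $\theta\in(\xi,\Theta)$ such that the points definable from those ordinals, reals, and members of $\pw_\theta(\bR)$ form an elementary substructure whose sets of reals are exactly $\pw_\theta(\bR)$.

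This substructure is a surjective image of $\bR$, so it collapses to $L_\beta(\pw_\theta(\bR))$ for some $\beta<\Theta$. The collapse fixes $\xi$ and all members of $I_\xi$. So the relation is definable from ordinals over $L_\beta(\pw_\theta(\bR))$. Take $\delta>\beta,\theta$. A model $M$ as in the statement contains all sets of Wadge rank $<\delta$, and so it computes $L_\beta(\pw_\theta(\bR))$.
\end{proof}

Let $\delta_\omega$ be the supremum of the next $\omega$ members of the Solovay sequence after $\delta$, and let $\delta^*<\eta$ be the two members following $\delta_\omega$. Put $K=\cH|\eta$, and fix a pair $(P,\Sigma)$ whose limit is $K$.

The sequence of all basic subsets of $\cH|\xi$ is OD, so it belongs to $K$. Fix an ordinal $p<\eta$ from which this sequence and $\xi,\delta,\delta_\omega,\delta^*,\vec a$ are definable in $K$. Then:
\begin{quote}
$(*)$\quad If $p\in Y\prec K$, then every basic subset of $\cH|\xi$ belongs to $Y$. It is fixed by every elementary map $Y\to K$ that fixes $p$.
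\end{quote}

\subsection{Good hulls and honest hulls}

Let $Y\prec K$ be countable, and let $\sigma_Y:Q_Y\to K$ be the inverse of its transitive collapse. Choose an iterate $(R,\Psi)$ of $(P,\Sigma)$ with $Y\subseteq\ran\pi_{R,\Psi}$. Let $\Lambda_Y$ be the pullback of $\Psi$ by $\pi_{R,\Psi}^{-1}\circ\sigma_Y$. By Fact~\ref{pairs}(2), $\Lambda_Y$ does not depend on $R$. If $(Q_Y,\Lambda_Y)$ is equivalent to $(P,\Sigma)$, we put
\[
\ell_Y=\pi_{Q_Y,\Lambda_Y}\circ\sigma_Y^{-1}:Y\to K .
\]

\begin{definition}
A countable $Y\prec K$ is \emph{good} if $p\in Y$, the map $\ell_Y$ is defined, and $\ell_Y(p)=p$. It is \emph{honest} if, in addition, $\ell_Y$ is the identity.
\end{definition}

These notions depend only on $p$ and on the rank of $(P,\Sigma)$ in the mouse order. So they are OD.

\begin{lemma}\label{ell}
Let $Y$ be good.
\begin{enumerate}
\item $\ell_Y(\alpha)\le\alpha$ for all ordinals $\alpha\in Y$, and $\ran\ell_Y$ is honest.
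\item If $Y\subseteq Y_1\prec K$ and $Y_1$ is countable, then $Y_1$ is good, and $\ell_Y(\alpha)\le\ell_{Y_1}(\alpha)$ for all ordinals $\alpha\in Y$. In particular, if $Y$ is honest, then $\ell_{Y_1}$ is the identity on $Y$.
\item For such $Y_1$, the set $Y^*=\ell_{Y_1}[Y]$ is good, and $\ell_{Y^*}\circ\ell_{Y_1}\rest Y=\ell_Y$.
\item The honest hulls form a club in $\ctb(K)$.
\item If $Y^\dagger\supseteq\ran\ell_Y$ is honest, then there is a good $Y_1\supseteq Y$ such that $\ell_{Y_1}$ extends $\ell_Y$ and has range $Y^\dagger$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The inequality is the Dodd--Jensen property. Let $(R,\Psi)$ be a common iterate of $(Q_Y,\Lambda_Y)$ and $(P,\Sigma)$. Using this $R$ in the definition, Fact~\ref{pairs}(2) shows that the pair attached to $\ran\ell_Y$ is again $(Q_Y,\Lambda_Y)$. So $\ran\ell_Y$ is honest.

(2) The strategy $\Lambda_Y$ is the pullback of $\Lambda_{Y_1}$ by the natural map $k:Q_Y\to Q_{Y_1}$. Thus $(Q_Y,\Lambda_Y)\le^*(Q_{Y_1},\Lambda_{Y_1})\le^*(P,\Sigma)$, and all three pairs are equivalent. Dodd--Jensen gives $\ell_Y(\alpha)\le\ell_{Y_1}(\alpha)\le\alpha$. In particular $\ell_{Y_1}(p)=p$.

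(3) By the proof of (1), $\ran\ell_{Y_1}$ has the same pair as $Y_1$. So the pair of $Y^*$ is $(Q_Y,\Lambda_{Y_1}^k)=(Q_Y,\Lambda_Y)$, and $\sigma_{Y^*}=\ell_{Y_1}\circ\sigma_Y$.

(4) The range of the direct limit map of an iterate of $(P,\Sigma)$ is honest if it contains $p$. So the honest hulls are cofinal. They are closed under increasing unions by (2).

(5) Choose an iteration $i:Q_Y\to Q_1$ by $\Lambda_Y$, with tail strategy $\Lambda_1$, such that $Y^\dagger\subseteq\ran\pi_{Q_1,\Lambda_1}$. Copy it onto an iterate of $P$ into which $Q_Y$ embeds, and follow the copy map by the direct limit map. This gives $\sigma:Q_1\to K$ with $\sigma\circ i=\sigma_Y$ such that the pair of $Y_2=\ran\sigma$ is $(Q_1,\Lambda_1)$.

Hence $\ell_{Y_2}=\pi_{Q_1,\Lambda_1}\circ\sigma^{-1}$, and this map extends $\ell_Y$. Let $Y_1=\ell_{Y_2}^{-1}[Y^\dagger]$. Apply (3) to $Y_1\subseteq Y_2$. Since $Y^\dagger$ is honest, we get $\ell_{Y_1}=\ell_{Y_2}\rest Y_1$.
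\end{proof}

\subsection{Generics over honest hulls}

\begin{lemma}\label{truth}
There is a formula $\varphi$ with the following property. Let $Y$ be honest, $\gamma\in Y\cap\xi$ and $b\in Y\cap\bB_\gamma$. Let $\bP\in Y\cap\cH|\xi$ be a poset, let $\dot s\in Y$ be a $\bP$-name for an element of $\gamma^\omega$, and let $h$ be $Y$-generic. Then $\dot s^h\in A^\gamma_b$ iff some condition in $h$ forces $\varphi(\dot s,\gamma,b,p)$ over $K$.
\end{lemma}

\begin{proof}
Let $Q=Q_Y$, and let bars denote preimages under $\sigma_Y$. The filter $\bar h=\sigma_Y^{-1}[h]$ is $Q$-generic, and $\dot s^h=\sigma_Y\circ\bar s$ for the corresponding $\bar s\in Q[\bar h]$. Let $\Lambda_0$ be the part of $\Lambda_Y$ that acts on $Q|\bar\delta$.

Since $Y$ is honest, Fact~\ref{pairs}(4) shows that $\sigma_Y\rest(Q|\bar\delta)$ is the direct limit map of $(Q|\bar\delta,\Lambda_0)$. Any level of $L(\Lambda_0,\bR)$ satisfying ZF computes this map, and so contains a surjection from $\bR$ onto $\delta$. By Lemma~\ref{delta}, such a level decides whether $\dot s^h\in A^\gamma_b$. It does so by a fixed formula, applied to $\Lambda_0$, $Q|\bar\delta$, $\bar s$ and the preimages of $\gamma,b,\vec a$.

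In a collapse of $\bR$, perform an $\bR$-genericity iteration of $Q$ above $\bar\delta$, using the Woodin cardinals below $\bar\delta_\omega$. The limit model $Q^*$ embeds into $K$, so it is wellfounded. The iteration lifts to $Q[\bar h]$ and fixes the parameters just listed. Also, $\bR^V$ is the set of reals of a symmetric collapse of $Q^*[\bar h]$.

By Fact~\ref{pairs}(5), $\Lambda_0$ is uniformly definable in this symmetric extension, which therefore computes a level of $L(\Lambda_0,\bR)$ satisfying ZF. By homogeneity of the collapse, ``$\dot s^h\in A^\gamma_b$'' is expressed by a fixed formula in $Q^*[\bar h]$. By elementarity the same formula expresses it in $Q[\bar h]$. Now apply the forcing theorem and $\sigma_Y$.
\end{proof}

\begin{lemma}\label{lift}
Let $Y$ be honest, let $\gamma\in Y\cap\xi$, and let $h\subseteq\bB_\gamma$ be $Y$-generic. For $b\in Y\cap\bB_\gamma$, we have $b\in h$ iff $\dot s_\gamma^h\in A^\gamma_b$.
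\end{lemma}

\begin{proof}
Let $b,b'\in\bB_\gamma$ and pick $s\in A^\gamma_{b'}$. Take a countable $X\prec V_\Omega$ containing $s,\gamma,b,b'$ and the club of honest hulls. Lemma~\ref{truth} applies to $X\cap K$ and $g_s\cap X$. It shows that if $b'\le b$, then $b'$ does not force $\neg\varphi(\dot s_\gamma,\gamma,b,p)$. It also shows that if $b'$ is incompatible with $b$, then $b'$ does not force $\varphi(\dot s_\gamma,\gamma,b,p)$.

So $b$ forces this formula, and every condition incompatible with $b$ forces its negation. Now apply Lemma~\ref{truth} to $Y$ and $h$.
\end{proof}

\subsection{Honesty is local}

The model $N$ cannot see which hulls of $K$ are honest, because $K\notin N$. It does see the OD sets
\[
S_\gamma=\{Y\cap\gamma: Y\text{ is honest and }\gamma\in Y\}\qquad(\gamma<\xi).
\]
We show that they control $\ell_Y$ below $\xi$, whatever the rest of $Y$ may be.

Define $\cH$-cardinals $\gamma(\beta)<\rho(\beta)<r(\beta)<\xi$ by recursion on $\beta<\xi$.
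\begin{itemize}
\item $\gamma(\beta)$ is the least $\cH$-cardinal above the first $\kappa_\alpha>\beta$ and above $r(\beta')$ for all $\beta'<\beta$.
\item $\rho(\beta)=(\nu^{++})^{\cH}$, where $\nu$ is the supremum of $\gamma(\beta)$ and the ordinals $\bB_\gamma$ for $\gamma\le\gamma(\beta)$.
\item $r(\beta)=(\rho(\beta)^+)^{\cH}$.
\end{itemize}
These three functions are basic.

Let $b_\beta\in\bB_{r(\beta)}$ be the index of $\{s\in r(\beta)^\omega:\ran s\in S_{r(\beta)}\}$, and let $\vec b=\langle b_\beta:\beta<\xi\rangle$. Then $\vec b\in K$, although $\vec b$ need not be basic.

Finally, let $U$ be the set of pairs $(\gamma,b)$ for which there are $\nu\in[\gamma,\Theta)$ and a club $C\subseteq\ctb(\nu)$ such that, for every $x\in C$, every enumeration of $x\cap\gamma$ belongs to $A^\gamma_b$. The set $U$ is basic. By Lemma~\ref{ell}(4), $(r(\beta),b_\beta)\in U$ for all $\beta$.

\begin{theorem}\label{local}
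Suppose $Y$ is good, $\beta\in Y\cap\xi$, $\vec b\rest\beta\in Y$ and $Y\cap r(\beta)\in S_{r(\beta)}$. Then $\ell_Y(\beta)=\beta$.
\end{theorem}

\begin{proof}
Suppose not, and take a counterexample $(Y,\beta)$ with $\beta$ least. Let $\zeta=\ell_Y(\beta)<\beta$ and $\rho=\rho(\beta)$. Fix an honest $Y'$ with $r(\beta)\in Y'$ and $Y'\cap r(\beta)=Y\cap r(\beta)$. Then $Y$ and $Y'$ have the same intersection with $\cH|r(\beta)$. In particular $\beta$, $\rho$ and $\vec b\rest\beta$ belong to $Y'$. We shall build an embedding that sends $\zeta$ to $\beta$, and then show that it can have no critical point.

Let $X^*\prec V_{\Omega+\omega}$ be countable and contain $\Omega$ and all the objects fixed so far. Choose countable $X_1\in X_2\in\cdots$, each an element of $X^*$ and an elementary submodel of $V_\Omega$, whose union is $X^*\cap V_\Omega$. Arrange that $X_1$ contains $\ran\ell_Y$ and the club of honest hulls. Then each $X_n\cap K$ is honest.

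By Lemma~\ref{ell}(5) there are good hulls $Y=Y_0\subseteq Y_1\subseteq\cdots$, each in $X^*$, such that the maps $\ell_n=\ell_{Y_n}$ extend one another and $\ran\ell_n=X_n\cap K$ for $n\ge1$. Let $\ell=\bigcup_n\ell_n$. Put
\[
Y'_n=\Hull^K(Y'\cup(Y_n\cap\rho)),\qquad \ell'_n=\ell_{Y'_n}.
\]
Every function $\rho^{<\omega}\to\rho$ in $Y'$ lies in $\cH|r(\beta)$, and hence in $Y_n$. So $Y'_n\cap\cH|\rho=Y_n\cap\cH|\rho$. By Lemma~\ref{ell}(2), $\ell'_n$ is the identity on $Y'$. For $n\ge1$ we thus have an isomorphism
\[
e_n=\ell'_n\circ\ell_n^{-1}:\ X_n\cap\cH|\ell(\rho)\ \longrightarrow\ \ran\ell'_n\cap\cH|\rho ,
\]
and $e_n\in X^*$. By $(*)$, $e_n$ preserves membership in every basic subset of $\cH|\xi$. Moreover
\begin{equation}\label{stable}
e_n(\ell(a))=a\quad\text{for all }a\in Y\cap\cH|\rho .
\end{equation}
In particular $e_n(\zeta)=\beta$.

\medskip\noindent\textit{Claim 1.} Let $\gamma\in X_n$ with $\gamma\le\gamma(\zeta)$, let $b\in X_n\cap\bB_\gamma$, and let $s\in X_n\cap\gamma^\omega$. Then $s\in A^\gamma_b$ iff $e_n\circ s\in A^{e_n(\gamma)}_{e_n(b)}$.

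\smallskip\noindent\textit{Proof.} The filter $g_s\cap X_n$ is generic over $X_n\cap K$. All dense subsets of $\bB_\gamma$ in $K$ lie in $\cH|\rho(\zeta)$, and $\rho(\zeta)=\ell(\rho)$. So $e_n[g_s\cap X_n]$ is generic for $\bB_{e_n(\gamma)}$ over the honest hull $\ran\ell'_n$. The sequence it determines is $e_n\circ s$. Apply Lemma~\ref{lift}. \hfill$\dashv$

\medskip
For a basic relation on bounded $\omega$-sequences and ordinals, the function sending $\gamma$ to the index of the restriction of the relation to $\gamma^\omega$ is basic. So Claim 1 shows that $e_n$ preserves every such relation, for arguments in $X_n$ that lie below $\gamma(\zeta)$.

\medskip\noindent\textit{Claim 2.} If $n\ge1$ and $\beta'\in Y_n\cap\beta$, then $\ell'_{n+1}(\beta')=\ell'_n(\beta')$.

\smallskip\noindent\textit{Proof.} Let $Y^*=\ell'_{n+1}[Y'_n]$ and $\beta^*=\ell'_{n+1}(\beta')<\beta$. By Lemma~\ref{ell}(3), $Y^*$ is good and $\ell_{Y^*}(\beta^*)=\ell'_n(\beta')$. Since $Y'\subseteq Y^*$, we have $\vec b\rest\beta^*\in Y^*$. By the minimality of $\beta$, it is enough to show that $Y^*\cap r(\beta^*)\in S_{r(\beta^*)}$.

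Put $\gamma=\ell(r(\beta'))$ and $b=\ell(b_{\beta'})$. Both belong to $X_n$, and $\gamma<\gamma(\zeta)$. Since $U$ is basic, $(\gamma,b)\in U$. So $X_n$ contains a club witnessing this, and therefore every enumeration of $X_n\cap\gamma$ belongs to $A^\gamma_b$. Choose such an enumeration $s$ in $X_{n+1}$.

We have $e_{n+1}(\gamma)=r(\beta^*)$. We also have $e_{n+1}(b)=b_{\beta^*}$, because $\ell'_{n+1}$ fixes $\vec b\rest\beta$. By Claim 1, the range of $e_{n+1}\circ s$ belongs to $S_{r(\beta^*)}$. That range is $\ell'_{n+1}[Y_n\cap r(\beta')]=Y^*\cap r(\beta^*)$. \hfill$\dashv$

\medskip
By Claim 2 and \eqref{stable}, for each $c\in X^*\cap(\zeta+1)$ the value $e_n(c)$ is the same for all $n$ with $c\in X_n$. Call it $e(c)$. The map $e$ is order preserving and takes its values in $X^*$. Since $e(\zeta)=\beta$, there is a least $c$ moved by $e$. Then $\omega<c<e(c)$ and $c\notin\ran e$. There are two cases.

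\medskip\noindent\textit{Case 1: $c=\kappa_\alpha$ for some $\alpha\ge0$.} Then $e(c)=\kappa_{e(\alpha)}$. So $e$ moves $\alpha$, and hence $\alpha=c$. By Fact~\ref{structure}(2), $c$ is singular in $\cH$.

Let $f$ be the $\cH$-least cofinal map from $\nu=\mathrm{cf}^{\cH}(c)$ into $c$, and let $f^*$ be the corresponding map for $e(c)$. For large $n$ we have $e_n(f)=f^*$. So $f^*$ has domain $e(\nu)=\nu$ and agrees with $f$ on $X^*\cap\nu$. Both maps belong to $X^*$, so they are equal. This is absurd, since $f^*$ is cofinal in $e(c)>c$.

\medskip\noindent\textit{Case 2: $\kappa_\alpha<c<\kappa_{\alpha+1}$ for some $\alpha\ge-1$.} Put $\kappa=\kappa_\alpha$. For $t\in I_\xi$, let $F_{t,\kappa,d}$ be the least surjection from $\kappa^\omega$ onto $d$ that is ordinal definable from $t$, if there is one. The relations ``$F_{t,\kappa,d}$ exists'' and ``$F_{t,\kappa,d}(z)=\nu$'' are basic.

We first find $t\in X^*\cap\kappa_{\alpha+1}^\omega$ and a successor ordinal $d\in X^*$ with $c<d\le\zeta+1$, such that $F=F_{t,\kappa,d}$ exists and $e_n\circ t$ is eventually constant.
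\begin{itemize}
\item If $\kappa_{\alpha+1}\le\zeta$, let $d=c+1$, and take any $t\in X^*$ given by Fact~\ref{structure}(1). The entries of $t$ are below $\zeta$. So $e_n\circ t$ is constant as soon as $t\in X_n$.
\item If $\zeta<\kappa_{\alpha+1}$, let $d=\zeta+1$. The set of $t\in\kappa_{\alpha+1}^\omega$ for which $F_{t,\kappa,d}$ exists is nonempty, by Fact~\ref{structure}(1). Its index in $\bB_{\kappa_{\alpha+1}}$ is obtained from $\zeta$ by a basic function, so it lies in the honest hull $\ran\ell_Y$. Apply Lemma~\ref{lift} to a generic filter containing this index. We obtain such a $t$ with all its entries in $\ran\ell_Y$, and by elementarity we may take $t\in X^*$. By \eqref{stable}, $e_n\circ t$ is constant.
\end{itemize}

Let $t^*\in X^*$ be the eventual value of $e_n\circ t$, and let $d^*=e(d-1)+1$. Then $d^*>c$. The map $e$ fixes $\kappa$ and every entry of every $z\in X^*\cap\kappa^\omega$. So by Claim 1, $F^*=F_{t^*,\kappa,d^*}$ exists, and
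\[
F^*(z)=e(F(z))\qquad\text{for all }z\in X^*\cap\kappa^\omega .
\]
But $F^*$ and $c$ belong to $X^*$, so $F^*(z)=c$ for some such $z$. This contradicts $c\notin\ran e$.
\end{proof}

\subsection{Clubs inside $N$}

From now on $V_\theta$ means $V_\theta^N$. The phrase ``for almost all $X$'' means that there is a set $a\in N$ such that the assertion holds for all sufficiently large limit $\theta<\xi$ and all countable $X\prec V_\theta$ with $a\in X$.

\begin{lemma}\label{club}
For each $\gamma<\xi$, we have $X\cap\gamma\in S_\gamma$ for almost all $X$.
\end{lemma}

\begin{proof}
Let $\nu=r(\gamma)$, and fix an honest $Y_0$ containing $\gamma$ and $\vec b$. Let $\mathcal F$ be the set of functions $\nu^{<\omega}\to\nu$ that belong to $Y_0$. It is a countable subset of $\cH|r(\gamma+1)$, so $\mathcal F\in N$. Let $\mathcal D$ be the set of members of $S_\nu$ that are closed under $\mathcal F$. Then $\mathcal D\in N$, and $\mathcal D$ is cofinal in $\ctb(\nu)$.

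If $x\subseteq\nu$ is countable and closed under $\mathcal F$, then $Y_x=\Hull^K(Y_0\cup x)$ is good and $Y_x\cap\nu=x$. If moreover $x\in\mathcal D$ and $\beta\in x\cap\gamma$, then $x\cap r(\beta)\in S_{r(\beta)}$. So $\ell_{Y_x}(\beta)=\beta$ by Theorem~\ref{local}.

Now suppose $\gamma,\mathcal F,\mathcal D\in X\prec V_\theta$, and let $x=X\cap\nu$. Then $x$ is closed under $\mathcal F$. Each $\beta\in x\cap\gamma$ lies in some $x'\in\mathcal D\cap X$, and $x'\subseteq x$. By Lemma~\ref{ell}(1),(2),
\[
\beta=\ell_{Y_{x'}}(\beta)\le\ell_{Y_x}(\beta)\le\beta .
\]
Also $\ell_{Y_x}(\gamma)=\gamma$, because $\gamma\in Y_0$. So the honest hull $\ran\ell_{Y_x}$ witnesses that $X\cap\gamma\in S_\gamma$.
\end{proof}

\begin{theorem}[Capturing]\label{capturing}
In $N$, let $\bP\subseteq Z$ be a poset, and let $\cA$ be a set of pairs of countable subsets of $Z$. There is an $E\subseteq\bP$ such that for almost all $X$ and every $X$-generic $g\subseteq\bP$,
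\[
(X\cap Z,g)\in\cA\iff g\cap E\ne\emptyset .
\]
\end{theorem}

\begin{proof}
Fix $\gamma<\xi$ and a surjection $f:\gamma^\omega\to Z$ in $N$, with $\gamma$ so large that $(f,\bP,\cA)$ is ordinal definable from some $t_0\in\gamma^\omega$. Fix an OD map $t\mapsto(f_t,\bP_t,\cA_t)$ that sends $t_0$ to $(f,\bP,\cA)$. We may assume that $\bP_t$ is always a nonempty poset included in the range of $f_t$.

Let $T$ be the OD tree of finite sequences $(t,s_0,s_1,\dots)$ from $\gamma^\omega$ such that the values $f_t(s_{2i})$ form a descending sequence in $\bP_t$. We call these values the \emph{conditions} of the node. A branch $w$ of $T$ determines the set $x_w=\{f_t(s_i):i<\omega\}$. It also determines the filter $g_w$ on $\bP_t\cap x_w$ generated by its conditions. The set of codes of branches $w$ with $(x_w,g_w)\in\cA_t$ is OD. We may assume that it is nonempty, so it equals $A^\gamma_b$ for some $b$.

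Let $\bV$ be the poset of pairs $(n,B)$, where $B$ is a nonempty OD set of nodes of $T$ of length $n$. Put $(m,B')\le(n,B)$ if $m\ge n$ and $u\rest n\in B$ for all $u\in B'$. Identify $\bV$ with its canonical copy in $\cH|\xi$. Let $\dot w$ be the natural $\bV$-name for the code of a branch, and let $F$ be the set of conditions that force $\varphi(\dot w,\gamma,b,p)$ over $K$. We say that a node $u$ \emph{lies in} $(n,B)$ if $u\in B$.

Let $E$ be the set of last conditions of those nodes that begin with $t_0$ and lie in a member of $F$. Then $E\in N$.

Choose an $\cH$-cardinal $\gamma'<\xi$ such that $\gamma$, $b$, $\dot w$, $\bV$ and all subsets of $\bV$ in $\cH$ belong to $\cH|\gamma'$. Almost all $X$ contain $\cH|\gamma'$, $f$, $\bP$, $t_0$, $T$, the relation ``lies in'', and $\gamma,b,\bV,\dot w,F$. By Lemma~\ref{club}, for almost all $X$ there is also an honest $Y$ with $Y\cap\cH|\gamma'=X\cap\cH|\gamma'$. Fix such $X$ and $Y$, and an $X$-generic $g$.

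\medskip\noindent\textit{Claim.} Let $u\in T\cap X$ begin with $t_0$ and have all its conditions in $g$. Then $u$ extends to a branch $w$, with all entries in $X$, such that $x_w=X\cap Z$, $g_w=g$, and
\[
h_w=\{(n,B)\in\bV\cap X: w\rest n\in B\}
\]
is $Y$-generic.

\smallskip\noindent\textit{Proof.} Let $D\in\cH$ be dense in $\bV$. Every node has an extension lying in a member of $D$. For otherwise the nodes of some fixed length with no such extension would form a condition with no extension in $D$.

Suppose now that $D\in X$, and that $u'\in X$ is a node beginning with $t_0$ whose last condition $q$ is in $g$. The last conditions of the extensions of $u'$ that lie in a member of $D$ form a set that is dense below $q$. This set belongs to $X$, so $g$ meets it. Hence $u'$ has an extension in $X$ that lies in a member of $D\cap X$ and has all its conditions in $g$.

There are only countably many $D\in X$. Interleave these steps with steps that list all of $X\cap\gamma^\omega$ and go below each member of $g$. The set $h_w$ is a filter on $\bV\cap X$ by elementarity. \hfill$\dashv$

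\medskip
For $w$ as in the claim, $\dot w^{h_w}$ is the code of $w$. So Lemma~\ref{truth} gives
\[
(X\cap Z,g)\in\cA\iff h_w\cap F\ne\emptyset .
\]
If the left side holds, take any such $w$. As $F$ is open, all sufficiently long initial segments of $w$ lie in members of $F$. So $g\cap E\ne\emptyset$.

Conversely, suppose $q\in g\cap E$. By elementarity there are $u\in X$ and $v\in F\cap X$ such that $u$ begins with $t_0$, has last condition $q$, and lies in $v$. All conditions of $u$ are in $g$. Extend $u$ to a branch $w$ as in the claim. Then $v\in h_w\cap F$, so $(X\cap Z,g)\in\cA$.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{main}}

Let $(Z_0,\theta)$ be suitable, and let $x$ be a set. Say that a nonempty $y\subseteq Z_0$ is \emph{$x$-closed} if
\begin{itemize}
\item $x\cap Z_0\subseteq y$ and $y$ is closed under pairs, and
\item whenever $A\in x\cap\pw(Z_0)$, $a\in y$ and $(a,u)\in A$ for some $u$, there is such a $u$ in $y$.
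\end{itemize}

\begin{lemma}\label{hull}
In $N$, let $X\prec V_\theta$ be countable with $Z_0\in X$, and let $y$ be countable and $X$-closed. Then there is a countable $X'\prec V_\theta$ with $X\subseteq X'$ and $X'\cap Z_0=y$.
\end{lemma}

\begin{proof}
Let $X'=\{f(a):f\in X\text{ is a function on }Z_0\text{ and }a\in y\}$. The constant functions show that $X\subseteq X'$. The identity function, and closure of $y$ under the graphs of functions into $Z_0$, show that $X'\cap Z_0=y$.

We check the Tarski--Vaught criterion. By pairing we may suppose there is one parameter, so let $V_\theta\models\exists v\,\chi(v,f(a))$ with $f\in X$ and $a\in y$. By suitability there is a function $h\in V_\theta$ on $Z_0$ whose range contains a witness to $\exists v\,\chi(v,f(a'))$ for every $a'\in Z_0$ that has one. We may take $h\in X$. The set $\{(a',u):V_\theta\models\chi(h(u),f(a'))\}$ belongs to $X$. So $V_\theta\models\chi(h(u),f(a))$ for some $u\in y$, and $h(u)\in X'$.
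\end{proof}

Now let $A\subseteq\ctb(Z)$ belong to $N$. Apply Theorem~\ref{capturing} to a one-element poset and the set of pairs whose first coordinate is in $A$. It shows that either $X\cap Z\in A$ for almost all $X$, or $X\cap Z\notin A$ for almost all $X$. So the club filter on $\ctb(Z)$ is an ultrafilter in $N$.

If $Z=Z_0$ is as in Fact~\ref{structure}(3), take a large $\theta$ with $(Z_0,\theta)$ suitable, and fix one $X\prec V_\theta$ containing the relevant parameter. The countable $X$-closed sets form a club in $\ctb(Z_0)$ that belongs to $N$. By Lemma~\ref{hull}, this club is included in $A$ or is disjoint from $A$. This proves Theorem~\ref{main}. \qed

\section{The proof of Theorem~\ref{cc}}

We use the forcing of Fact~\ref{choice}, and write $\bP_\beta=\bC*\dot{\bQ}_\beta$.

\subsection{End extensions}

Suppose $\omega_1\le\lambda<\nu$, and suppose $q_0\in\bP=\bP_\beta$ forces, in the class forcing, that $\lambda$ is a cardinal and $\nu=\lambda^+$. It is easy to find \emph{some} generic hulls that can be extended at $\nu$ without changing them below $\lambda$. Capturing turns ``some'' into ``all''.

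\begin{lemma}\label{end}
In $N$ there are arbitrarily large $\theta$, and for each of them a set $a\in V_\theta$, such that the following holds. Suppose $X\prec V_\theta$ is countable, $a\in X$, and $g\subseteq\bP$ is $X$-generic with $q_0\in g$. Then there are a countable $X'\prec V_\theta$ with $X\subseteq X'$ and an $X'$-generic $g'\supseteq g$ such that
\[
X'\cap\lambda=X\cap\lambda\qquad\text{and}\qquad X'\cap\nu\ne X\cap\nu .
\]
\end{lemma}

\begin{proof}
Let $Z_0\supseteq\bP\cup\pw(\bP)\cup\nu$ be as in Fact~\ref{structure}(3), and let $Z=Z_0\cup\pw(Z_0)$. Put $(x,g)\in\cA$ if there are a countable $x$-closed $y\subseteq Z_0$ and a filter $g'\supseteq g$ on $\bP\cap y$ such that
\begin{itemize}
\item $g'$ meets every dense subset of $\bP$ that belongs to $y$, and
\item $y\cap\lambda=x\cap\lambda$ and $y\cap\nu\ne x\cap\nu$.
\end{itemize}
Let $E$ and a parameter $a_0$ be given by Theorem~\ref{capturing}. Take $\theta$ large with $(Z_0,\theta)$ suitable, and put $a=(a_0,E,Z_0,\bP,q_0)$.

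By Lemma~\ref{hull}, it is enough to show that $(X\cap Z,g)\in\cA$ for all $X$ and $g$ as in the statement. Since $E\in X$, it is enough to show that $E$ is predense below $q_0$.

Let $q\le q_0$. Every class generic extension through $q$ satisfies ZFC. So it contains an elementary submodel $M$ of $(V_\theta^N,\in,G*H_\beta)$ of size $\lambda$ with $\lambda\cup\{a\}\subseteq M$, and then $\nu\not\subseteq M$. By Fact~\ref{choice}(1) there are $\beta'\ge\beta$ and $q'\le q$ in $\bP_{\beta'}$ such that $q'$ forces that the $\bP_{\beta'}$-extension contains an $M$ with $\lambda\cup\{a\}\subseteq M$ and $\nu\not\subseteq M$ that is elementary in this structure.

Take a countable $X^*\prec V_{\theta^*}$, for a large $\theta^*$, that contains all these objects. Let $g^*\subseteq\bP_{\beta'}$ be $X^*$-generic with $q'\in g^*$. The corresponding generic extension of the transitive collapse of $X^*$ contains such an $M$. Let $X\subseteq X^*$ be the image of $M$ under the inverse of the collapse. It is a countable set in $N$, and
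\[
a\in X\prec V_\theta,\qquad X\cap\lambda=X^*\cap\lambda,\qquad X\cap\nu\ne X^*\cap\nu .
\]
Since $M$ is elementary with the generic filter as a predicate, $g=g^*\cap\bP\cap X$ is $X$-generic.

Now $y=X^*\cap Z_0$ and $g'=g^*\cap\bP$ witness that $(X\cap Z,g)\in\cA$. So $g$ contains a member of $E$. That member lies in $g^*$, and hence it is compatible with $q$.
\end{proof}

\subsection{Chang's Conjecture}

The case $\lambda=\omega$ is trivial. For $\lambda\ge\omega_1$, Skolem functions reduce the principle to the following statement: for every $F:[\lambda^+]^{<\omega}\to\lambda$ there is an uncountable $B\subseteq\lambda^+$ such that $F$ takes only countably many values on $[B]^{<\omega}$.

Suppose $q_0$ forces that $\nu=\lambda^+$ and that $\dot F$ is a counterexample. By Fact~\ref{choice}(1) we may assume that $q_0\in\bP=\bP_\beta$ and that $\dot F$ is a $\bP$-name. Take $\theta$ and $a$ from Lemma~\ref{end}. Let $X_0\prec V_\theta$ be countable with $a,\dot F\in X_0$, and let $g_0$ be $X_0$-generic with $q_0\in g_0$. The union of the first coordinates of the members of $g_0$ is a condition $c\in\bC$ with domain $X_0\cap\omega_1$. Let $G\subseteq\bC$ be generic with $c\in G$.

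In $N[G]$, use $DC_{\omega_1}$ and Lemma~\ref{end} to build an increasing continuous sequence $\langle(X_i,g_i):i<\omega_1\rangle$ such that for all $i$,
\begin{itemize}
\item $X_i\prec V_\theta^N$ is countable and $g_i$ is $X_i$-generic;
\item $X_i\cap\lambda=X_0\cap\lambda$ and $X_{i+1}\cap\nu\ne X_i\cap\nu$.
\end{itemize}
At limit stages the unions belong to $N$, since $G$ adds no $\omega$-sequences. They clearly retain these properties. The set $B=\bigcup_i X_i\cap\nu$ has size $\omega_1$.

Let $(c',\dot q)\in g_i$. The domain of $c'$ belongs to $X_i\cap\omega_1=X_0\cap\omega_1$, and $c'$ is compatible with the first coordinate of every member of $g_0$. So $c'\subseteq c$, and therefore $c'\in G$. It follows that
\[
\Big\{\dot q^G:(c',\dot q)\in\bigcup_i g_i\text{ for some }c'\Big\}
\]
is a directed subset of $\bQ_\beta$ of size at most $\omega_1$. Take a generic $H$ containing a lower bound of it. Then $\bigcup_i g_i\subseteq G*H_\beta$, and in particular $q_0\in G*H_\beta$.

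If $s\in[B]^{<\omega}$, then $s\in X_i$ for some $i$. Some condition in $g_i$ decides $\dot F(s)$, and the value belongs to $X_i\cap\lambda=X_0\cap\lambda$. So $F$ takes only countably many values on $[B]^{<\omega}$. This contradicts the choice of $q_0$ and proves clause 1.

\subsection{Definable sets}

Work in $N[G][H]$. By Fact~\ref{choice}(3), every subset of $\ctb(\lambda)$ or of $\lambda^\omega$ that is definable from a countable sequence of ordinals belongs to $N$. The structures $V_\theta^N$ now have Skolem functions, and their countable elementary submodels belong to $N$. So the first assertion of clause 2 follows from Theorem~\ref{main}.

For the second, let $A\subseteq\lambda^\omega$ belong to $N$. Apply Theorem~\ref{capturing} to the poset $\lambda^{<\omega}$ and the set of pairs $(x,g)$ with $\bigcup g\in A$. This gives $E$, a parameter $a$, and a large $\theta$.

For $s\in\lambda^\omega$, let $X_s$ be the Skolem hull of $\{a\}\cup\ran s$ in $V_\theta^N$. For each Skolem term $\tau$ and each $k$, consider the following requirement on $s$: if $\tau(a,s\rest k)$ is a dense subset of $\lambda^{<\omega}$, then it contains an initial segment of $s$. Each requirement defines a dense open set, and there are countably many of them. So for comeager many $s$, the initial segments of $s$ form an $X_s$-generic filter. For such $s$, we have $s\in A$ iff some initial segment of $s$ is in $E$. Thus $A$ differs from an open set by a meager set. This proves Theorem~\ref{cc}. \qed

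\section{Summary}

Hod pairs enter the argument only in the proof of Theorem~\ref{capturing}. The minimality of $N$ enters that proof only in the two cases at the end of Theorem~\ref{local}. What follows Theorem~\ref{capturing} takes place inside $N$ and its forcing extensions, so we have in fact proved the following.

\begin{theorem}[Summary]
Let $M$ be a model of $ZF+DC$ that satisfies the conclusion of Theorem~\ref{capturing} and clause 3 of Fact~\ref{structure}.
\begin{enumerate}
\item In $M$, the club filter on $\ctb(Z)$ is an ultrafilter for every nonempty $Z$.
\item If $M$ has a class forcing with the properties in Fact~\ref{choice}, then the extension satisfies the theory of Theorem~\ref{cc}.
\end{enumerate}
Under $(\dagger)$, every minimal Nairian model satisfies all of these hypotheses.
\end{theorem}

We do not know whether Theorem~\ref{local} or Theorem~\ref{main} holds for Nairian models that are not minimal.

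\end{document}
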